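\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{hyperref}

\def\ddefloop#1{\ifx\ddefloop#1\else\ddef{#1}\expandafter\ddefloop\fi}
\def\ddef#1{\expandafter\def\csname bb#1\endcsname{\mathbb{#1}}%
\expandafter\def\csname ff#1\endcsname{\mathfrak{#1}}%
\expandafter\def\csname cc#1\endcsname{\mathcal{#1}}}
\ddefloop ABCDEFGHIJKLMNOPQRSTUVWXYZ\ddefloop

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Gr}{Gr}
\newcommand{\Db}{\ccD^b}
\newcommand{\Gm}{\bbG_m}
\newcommand{\RG}{\mathbf R\Gamma}
\newcommand{\oM}{\overline{\ccM}}
\newcommand{\oQ}{\overline{\ccQ}}
\newcommand{\RM}{\bbR\overline{\ccM}}
\newcommand{\RQ}{\bbR\overline{\ccQ}}
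\newcommand{\oc}{\overline{c}}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{construction}[subsubsection]{Construction}

\title{Derived categories of stable maps and quasi-maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We decompose the derived category of the derived moduli space of stable maps to $\bbP^r$, in every genus, into derived categories of quasi-map spaces. Full faithfulness of the last component is the push-forward theorem of Kern--Mann--Manolache--Picciotto. The decomposition comes from a wall-crossing theorem for derived categories which holds for all projective GIT targets. It also gives a full decomposition for Grassmannians, and a decomposition up to a Verdier quotient for toric varieties and for complete intersections of low degree. For quadrics the quotient cannot be avoided.
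\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

{\bf Statements of the main results.}
Kern, Mann, Manolache and Picciotto \cite{KMMP} lift the contraction of rational tails to a morphism of derived stacks
\[
\oc:\RM_{g,n}(\bbP^r,d)\to\RQ_{g,n}(\bbP^r,d)
\]
from stable maps to quasi-maps, and they prove that $\oc_*\ccO=\ccO$. Equivalently, $\oc^*$ is fully faithful on perfect complexes. We go further in two steps. First we determine the whole complement of the image of $\oc^*$. Then we replace $\bbP^r$ by an arbitrary GIT target, for which a contraction need not exist. We assume throughout that $2g-2+n\ge0$, and $\Db$ denotes the category of bounded complexes with coherent cohomology.

\begin{theorem}\label{thm:Pr}
Let $r,d\ge1$ and put $\eta_e=(r+1)\binom{e+1}{2}-2$. Let $I$ be the set of multisets $\mu=\{(e_1,j_1),\dots,(e_l,j_l)\}$ with $l\ge0$, $e_i\ge1$, $1\le j_i\le\eta_{e_i}$ and $\sum e_i\le d$. Put
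\[
\RQ_\mu=\bigl[\,\RQ_{g,n+l}(\bbP^r,d-\textstyle\sum e_i)\,/\Aut\mu\,\bigr],
\]
where $\Aut\mu\subset S_l$ permutes those new markings which carry the same pair.
\begin{enumerate}
\item There are semiorthogonal decompositions
\begin{align*}
\Db(\RM_{g,n}(\bbP^r,d))&=\langle\,\Db(\RQ_\mu):\mu\in I\,\rangle,\\
\Perf(\RM_{g,n}(\bbP^r,d))&=\langle\,\Perf(\RQ_\mu):\mu\in I\,\rangle.
\end{align*}
\item The last component is $\mu=\emptyset$, and it is embedded by $\oc^*$.
\item In particular $G_*(\oM_{g,n}(\bbP^r,d))\simeq\bigoplus_{\mu\in I}G_*(t_0\RQ_\mu)$.
\end{enumerate}
\end{theorem}

Now let $X=W/\!/G$ be a GIT target (see \S\ref{sec:notation}) and let $\ccX=[W/G]$. A \emph{fixed tail} is a quasi-map $u:\bbP^1\to\ccX$ of positive degree which is invariant under rotation and has no base point at $\infty$. Fixed tails form a projective derived scheme $F$, which maps to $X$ by evaluation at $\infty$. We call its connected components $F_\alpha$ \emph{types}, and we write $\beta_\alpha$ for the class of a tail of type $\alpha$.

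A fixed tail is given by a cocharacter of $G$. If this cocharacter acts on the tangent complex of $\ccX$ at $u(0)$ with weights $m$ of virtual multiplicity $c_m$, we put
\begin{equation}\label{eq:eta}
\eta_\alpha=\sum_{m\in\bbZ}c_m\,\frac{m(m+1)}2-2 .
\end{equation}
The space $\Ob(u)=H^1(\bbP^1,u^*\bbT_\ccX)^\vee$ is graded, the coordinate on $\bbP^1$ having weight $1$. We call $u$ \emph{positively obstructed} if $\Ob(u)$ has a positive weight, and \emph{negatively obstructed} if it has a negative weight.

A \emph{label} is a pair $(\alpha,j)$ of a type and an integer. Let $\ffY=\ffY_{g,n}(\beta)$ be a stack of quasi-maps defined by a stability condition, and let $\mu=\{(\alpha_i,j_i)\}_{i=1}^l$ be a multiset of labels. We put
\begin{equation}\label{eq:decorate}
\ffY_\mu=\Bigl[\Bigl(\ffY_{g,n+l}(\beta-\textstyle\sum\beta_{\alpha_i})\times_{X^l}\prod_iF_{\alpha_i}\Bigr)\big/\Aut\mu\Bigr].
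\end{equation}
The next theorem has no positivity or convexity hypothesis.

\begin{theorem}\label{thm:wall}
Let $X$ be a GIT target and let $\beta$ have degree $d$. The types of degree at most $d$ fall into a finite sequence of \emph{walls}. Each wall has a quasi-smooth stack of quasi-maps $\ffY$ with two open Deligne--Mumford substacks $\ffY^\pm$. The first $\ffY^+$ is $\RM_{g,n}(X,\beta)$, each $\ffY^-$ is the next $\ffY^+$, and the last $\ffY^-$ is $\RQ_{g,n}(X,\beta)$. At every wall, the window subcategories $\ccW\subset\Db(\ffY)$ and $\ccW^\pm_\mu\subset\Db(\ffY_\mu)$ of \S\ref{ss:onewall} have the following properties.
\begin{enumerate}
\item There are two semiorthogonal decompositions
\[
\langle\,\ccW^+_\mu:\mu\in I^+\rangle=\ccW=\langle\,\ccW^-_\mu:\mu\in I^-\rangle ,
\]
where $I^\pm$ is the set of multisets of labels $(\alpha,j)$ with $\alpha$ on the wall and $1\le j\le\mp\eta_\alpha$.
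\item The restriction functors $\ccW^\pm_\mu\to\Db(\ffY^\pm_\mu)$ are Verdier quotients.
\item The functors $\ccW^-_\mu\to\Db(\ffY^-_\mu)$ are equivalences for all $\beta$ and $\mu$ if and only if no fixed tail on the wall is positively obstructed. The same holds for $\ccW^+_\mu$ and negatively obstructed tails.
\end{enumerate}
\end{theorem}

When the signs at all walls agree, the walls can be composed.

\begin{theorem}\label{thm:all}
Suppose that $\eta_\alpha\ge0$ for all types. Write $\RM=\RM_{g,n}(X,\beta)$, and let $I$ be the set of multisets of labels $(\alpha,j)$ with $1\le j\le\eta_\alpha$ and of total degree at most $d$.
\begin{enumerate}
\item If no fixed tail is negatively obstructed, then $\Db(\RM)$ has a Verdier quotient with a semiorthogonal decomposition $\langle\Db(\RQ_\mu):\mu\in I\rangle$. Moreover, the categories $\Perf(\RQ_\mu)$ embed in $\Perf(\RM)$ as a semiorthogonal sequence, and the embedding for $\mu=\emptyset$ sends $\ccO$ to $\ccO$.
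\item If no fixed tail is positively obstructed, then $\Db(\RM)$ is a Verdier quotient of a category with a semiorthogonal decomposition $\langle\Db(\RQ_\mu):\mu\in I\rangle$.
\item If both conditions hold, then
\[
\Db(\RM)=\langle\Db(\RQ_\mu):\mu\in I\rangle,\qquad\Perf(\RM)=\langle\Perf(\RQ_\mu):\mu\in I\rangle .
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:examples}
With the standard GIT presentations:
\begin{enumerate}
\item Theorem \ref{thm:all}(1) applies to every smooth complete intersection in $\bbP^r$ of degrees $l_i\ge2$ with $\sum l_i^2\le r+1$, except the quadric surface.
\item Theorem \ref{thm:all}(2) applies to every smooth projective toric variety.
\item Theorem \ref{thm:all}(3) applies to $\Gr(k,N)$ for $k<N$ and $2k\le N+2$, and so to a presentation of every Grassmannian.
\end{enumerate}
\end{corollary}

One would like Theorem \ref{thm:all}(3) to hold whenever all $\eta_\alpha$ are non-negative. This is false. For a quadric of dimension at least $3$ there is in general no fully faithful functor at all from $\Db(\RQ)$ to $\Db(\RM)$ (see Proposition \ref{prop:quadric}).
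\\

{\bf Outline of the paper.}

In \S\ref{sec:notation} we fix conventions and recall some standard facts.

In \S\ref{sec:tails} we study fixed tails. We check the hypotheses of Theorem \ref{thm:all} for the targets of Corollary \ref{cor:examples}, and we compute the weights of the cotangent complex (see Lemma \ref{lem:cotangent}).

In \S\ref{sec:walls} we show that each $\epsilon$-wall of quasi-map theory is locally a variation of GIT for a torus (see Proposition \ref{prop:git}). This divides it into the walls of Theorem \ref{thm:wall}.

In \S\ref{sec:local} we cover $\ffY$ by quotients of Koszul algebras (see Proposition \ref{prop:charts}) and decompose the derived category of such a chart (see Proposition \ref{prop:localSOD}).

In \S\ref{sec:main} we glue these decompositions and prove the three theorems.
\\

{\bf Historical note.}
Virtual classes of stable maps and stable quotients were compared by Marian--Oprea--Pandharipande \cite{MOP} and Toda \cite{To11}. Ciocan-Fontanine--Kim--Maulik \cite{CKM} defined $\epsilon$-stable quasi-maps to GIT quotients. The wall-crossing formula for their virtual classes is due to Ciocan-Fontanine--Kim \cite{CK} for complete intersections and to Zhou \cite{Zh} in general. Zhang--Zhou \cite{ZZ} proved the $K$-theoretic formula, and the condition $\sum l_i^2\le r+1$ is familiar from quantum $K$-theory \cite{GT}. These results, like \cite{KMMP}, concern one class or one sheaf on the moduli space, and do not describe its derived category.

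In genus zero, Musta\c t\u a--Musta\c t\u a \cite{MM} factor contractions of stable maps to $\bbP^r$ into weighted blow-ups along local embeddings. Theorem \ref{thm:Pr} can be read as a form of Orlov's blow-up formula \cite{Or} for a derived, all-genus version of this picture. For Grassmannians there is in general no contraction morphism \cite{PR}. The stack which contains both sides of an $\epsilon$-wall appears in \cite{Zh}. For the target $\bbP^r$, Stephens \cite{St} shows that it has a good moduli space and two $\Theta$-stratifications, and proposes an extension to general targets. Her work is the closest to our \S\ref{sec:walls}.

Window categories are due to Segal \cite{Se}, Halpern-Leistner \cite{HL15} and Ballard--Favero--Katzarkov \cite{BFK}. For quasi-smooth stacks they were developed by Halpern-Leistner \cite{HL20}, under a sign condition on the weights of obstructions, and by Toda \cite{To21} without this condition; see also \cite{BPT}. The results of \S\ref{ss:properties} are a torus version of their theorems, and the idea of gluing over a good moduli space is also theirs. We give direct proofs because we need a form which is symmetric in the tails. Verdier quotients like those of Theorem \ref{thm:all}(1) occur for blow-ups of cones in the work of Kuznetsov \cite{Ku} and Efimov \cite{Ef}.
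\\

{\bf Further directions.}
We do not describe the kernels of the Verdier quotients. For complete intersections we expect them to be built from Kuznetsov components of the spaces of tails. If obstructions of both signs occur, or if some $\eta_\alpha$ is negative, we obtain only the wall-by-wall statement of Theorem \ref{thm:wall}. Orbifold targets are not treated.

\section{Notation}\label{sec:notation}

\begin{itemize}
\item The base field is $\bbC$. Stacks are derived unless we say otherwise, and $t_0$ is the truncation. We identify the \'etale morphisms to a stack with those to its truncation. Categories are stable $\infty$-categories, functors are derived, and $\Hom$ denotes the complex of morphisms.

\item In a semiorthogonal decomposition $\langle\ccA_i\rangle$ we have $\Hom(\ccA_j,\ccA_i)=0$ for $j>i$, and every object is a finite extension of objects of the $\ccA_i$. An exact functor is a \emph{Verdier quotient} if it identifies its target with the quotient of its source by its kernel. For a stack of finite type with affine stabilisers, restriction of $\Db$ to an open substack is a Verdier quotient. This follows from the compact generation of ind-coherent sheaves \cite{DG} and the extension of coherent sheaves.

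\item A \emph{GIT target} consists of an affine variety $W$ with local complete intersection singularities, a connected reductive group $G$ acting on it, and a character $\theta$. As in \cite{CKM}, we ask that $W^{ss}=W^s$ be non-empty and smooth, with free $G$-action. We also ask that $\bbC[W]^G=\bbC$, so that $X=W^s/G$ is projective. We replace $\theta$ by a multiple whose ring of semi-invariants is generated in degree one. This gives a morphism $\ccX\to[\bbC^{r+1}/\Gm]$ which restricts over $\bbP^r$ to a closed embedding $X\subset\bbP^r$.

\item $\ffM_{g,n}$ is the stack of prestable curves. $\ffQ=\ffQ_{g,n}(X,\beta)$ is the stack of maps $u:C\to\ccX$ of class $\beta$ for which the \emph{base locus} $u^{-1}(\ccX\setminus X)$ is a finite set of smooth unmarked points. It is open in a derived mapping stack over $\ffM_{g,n}$, with relative tangent complex $\RG(C,u^*\bbT_\ccX)$. This complex lies in degrees $0$ and $1$ \cite[\S4.5]{CKM}, so $\ffQ$ is quasi-smooth. Degrees, and lengths of base points, are those of the induced quasi-map to $\bbP^r$.

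\item A \emph{tail} is a smooth rational component whose only special point is a node. An \emph{$e$-tail} is a tail of degree $e$.

\item $\ccQ_e\subset\ffQ$ is defined by three conditions: $\omega_C^{\log}$ is positive on components of degree zero, base points have length at most $e$, and tails have degree greater than $e$. This is $1/e$-stability, and $t_0\ccQ_e$ is a proper Deligne--Mumford stack \cite[Theorem 7.1.6]{CKM}. We have $\ccQ_0=\RM_{g,n}(X,\beta)$, and $\ccQ_e=\RQ_{g,n}(X,\beta)$ for $e\ge d$.

\item For a finite complex $N$ of $\Gm$-representations, $|N|$ is the weight of $\det N$, and $N_{>0}$, $N_{<0}$ are the parts of positive and negative weight.

\item $\Theta_\pm=[\bbA^1/\Gm]$, with coordinate of weight $\pm1$. Let $H$ be a diagonalisable group and let $A$ be a dg algebra which is semi-free on $H$-homogeneous generators. Then $\Map(B\Gm^l,[\Spec A/H])$ is a disjoint union indexed by the homomorphisms $\Gm^l\to H$. Each term is the closed substack of $[\Spec A/H]$ obtained by killing the generators of non-zero $\Gm^l$-weight. For maps from $\Theta_+^l$ (resp.\ $\Theta_-^l$) one kills only the generators with some negative (resp.\ positive) weight. See \cite[\S1]{HL14} and \cite[\S1]{HL20}.
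\end{itemize}

\section{Fixed tails}\label{sec:tails}

\subsection{Types and their weights}

Let $\Gm$ act on $\bbP^1$ so that the coordinate $w$ has weight $1$.

\begin{definition}
$F$ is the open substack of $\Map([\bbP^1/\Gm],\ccX)$ of maps which have positive degree and send $\infty$ to $X$. A tail of a quasi-map is \emph{fixed} if it is a point of $F$ for some coordinate which puts the node at $\infty$.
\end{definition}

A point of $F$ is constant on $\bbP^1\setminus0$. On $\bbA^1$ it has the form $w\mapsto\lambda(w)x$, for a non-trivial cocharacter $\lambda$ of $G$ and a point $x\in W^s$. More precisely,
\[
t_0F=\bigsqcup_\lambda\,(W_\lambda\cap W^s)/P_\lambda ,
\]
where $\lambda$ is taken up to conjugacy, $P_\lambda$ is its parabolic subgroup, and $W_\lambda$ is the closed locus where $\lim_{w\to0}\lambda(w)x$ exists (see \cite[\S1]{HL14} and \cite{We}). Each term is closed in a flag bundle over $X$, so it is projective. The tangent complex of $F$ is the invariant part of $\RG(\bbP^1,u^*\bbT_\ccX)$, so $F$ is quasi-smooth.

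There are finitely many types of each degree. To see this, embed $W$ in a representation. The cocharacters of a maximal torus with $W_\lambda\cap W^s\neq\emptyset$ then fill finitely many rational polyhedral cones. By stability, the degree $\langle\theta,\lambda\rangle$ is positive on these cones away from the origin.

Fix a faithful representation $V$ of $G$ and regard it as a vector bundle on $\ccX$. For $u\in F_\alpha$ put $\bbE_u=\RG(\bbP^1,u^*\bbT_\ccX)^\vee$ and
\[
\eta^+_\alpha=|(\bbE_u)_{>0}|-1,\qquad
\eta^-_\alpha=1-|(\bbE_u)_{<0}|,\qquad
h_\alpha=|\RG(\bbP^1,u^*V)^\vee| .
\]
These integers are locally constant on $F$. We call $h_\alpha$ the \emph{height} of $\alpha$.

The pull-back by $u$ of a vector bundle on $\ccX$ has weight zero at $\infty$, so it is a sum of equivariant line bundles $\ccO(m[0])$. We have:
\begin{equation}\label{eq:line}
\begin{aligned}
&H^0(\ccO(m[0]))^\vee\text{ has weights }0,1,\dots,m &&\text{for }m\ge0,\\
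&H^1(\ccO(m[0]))^\vee\text{ has weights }-1,\dots,m+1 &&\text{for }m\le-2,
\end{aligned}
\end{equation}
and all other cohomology groups vanish. Hence $|\RG(\ccO(m[0]))^\vee|=m(m+1)/2$ for all $m$. An equivariant $K$-class on $\bbP^1$ is determined by its restrictions to $0$ and $\infty$. So the number \eqref{eq:eta} is
\[
\eta_\alpha=\eta_\alpha^+-\eta_\alpha^- .
\]

\subsection{Examples}\label{ss:examples}

\begin{lemma}\label{lem:signs}
\begin{enumerate}
\item If $W$ is smooth, no fixed tail is positively obstructed.
\item Suppose that $W$ is smooth and that an algebraic group acts on $W$, commuting with $G$ and transitively on $X$. Then $\Ob(u)=0$ for all $u$.
\item Let $W'$ be as in (2), and let $W\subset W'$ be the zero scheme of a regular equivariant section of a representation $R$. Then no fixed tail is negatively obstructed.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), $H^1(u^*\bbT_\ccX)$ is a quotient of $H^1(u^*T_W)$, and we apply \eqref{eq:line}. In (2), the map $u^*\mathfrak g\to u^*T_W$ is generically injective, so $u^*\bbT_\ccX$ is a sheaf. The Lie algebra of the second group gives global sections which generate it generically. So its $H^1$ vanishes. In (3), $H^1(u^*\bbT_\ccX)$ is a quotient of $H^0(u^*R)$ by (2), and we apply \eqref{eq:line} again.
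\end{proof}

With Lemma \ref{lem:signs}, the next three examples reduce Corollary \ref{cor:examples} to Theorem \ref{thm:all}.

\begin{example}[Complete intersections]\label{ex:ci}
Let $W\subset\bbC^{r+1}$ be the cone over a smooth complete intersection of positive dimension and degrees $l_i\ge2$. There is one type of each degree $e\ge1$. It has $F_e=X$ and
\[
\eta_e=\frac{e^2}2\Bigl(r+1-\sum l_i^2\Bigr)+\frac e2\Bigl(r+1-\sum l_i\Bigr)-2 .
\]
If $\sum l_i^2\le r+1$, then $\eta_e\ge\eta_1=(r+1-\sum l_i^2)+\sum\binom{l_i}2-2$. This is negative only for the quadric surface. With no equations we get the numbers of Theorem \ref{thm:Pr}, and then $\eta_e^-=1$.
\end{example}

\begin{example}[Toric varieties]
Let $v_\rho$ be the generators of the rays of the fan. A type is a non-zero integral relation $\sum d_\rho v_\rho=0$ such that the rays with $d_\rho<0$ span a cone of the fan. We have $\eta=\sum d_\rho(d_\rho+1)/2-2$. The rays of a cone are linearly independent, and the cone contains no other ray. So at least two of the $d_\rho$ are positive, and $\eta\ge0$.
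\end{example}

\begin{example}[Grassmannians]
Let $X=\Hom(\bbC^k,\bbC^N)/\!/GL_k$ with $k<N$. The types are the non-zero sequences $d_1\ge\dots\ge d_k\ge0$, and each $F_\alpha$ is a flag bundle over $X$. We have
\[
\eta=N\sum_i\binom{d_i+1}2-\sum_{i<j}(d_i-d_j)^2-2\ \ge\ \Bigl(\frac N2-k+1\Bigr)\sum_i d_i^2+\frac N2\sum_i d_i-2 .
\]
If $2k\le N+2$, this is at least $N-k-1\ge0$.
\end{example}

\subsection{Cotangent complex at a quasi-map with fixed tails}

\begin{lemma}\label{lem:cotangent}
Let $u_1,\dots,u_k$ be distinct fixed tails of a quasi-map $(C,u)$, of types $\alpha_i$. Let $T=\prod T_i=\Gm^k$ rotate them. The cotangent complex of $\ffQ$ at $(C,u)$ splits as $\bbL_0\oplus\bbL_1\oplus\dots\oplus\bbL_k$, with the following properties.
\begin{enumerate}
\item $\bbL_0$ is the invariant part. Gluing identifies it with the cotangent complex of $(\ffQ_{g,n+k}\times_{X^k}F^k)\times BT$.
\item For $i\ge1$, $T$ acts on $\bbL_i$ through $T_i$. We have $|(\bbL_i)_{>0}|=\eta^+_{\alpha_i}$ and $|(\bbL_i)_{<0}|=-\eta^-_{\alpha_i}$.
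\item $H^{-1}(\bbL_i)$ embeds in the part of $\Ob(u_i)$ of non-zero weight. The two are equal if $k=1$ and $u$ is a constant map on the rest of $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C'$ be the rest of the curve. There are $T$-equivariant triangles
\begin{gather*}
\RG(C,u^*\bbT_\ccX)\to\bbT_\ffQ|_{(C,u)}\to\bbT_{\ffM_{g,n}}|_C,\\
\RG(C,u^*\bbT_\ccX)\to\RG(C',u^*\bbT_\ccX)\oplus\bigoplus_i\bbE_{u_i}^\vee\to\bigoplus_iT_{u_i(\infty)}X .
\end{gather*}
The torus acts trivially on $C'$ and on $X$. The invariant part of the cotangent complex of $\ffM_{g,n}$ is the cotangent complex of $\ffM_{g,n+k}\times BT$. The remaining part consists of two lines for each $i$. One is the smoothing parameter of the node, of $T_i$-weight $-1$ in degree $0$. The other is dual to the translation $\partial_w$, and has $T_i$-weight $1$ in degree $1$. This gives (1), (2) and the embedding in (3).

In the last case, $u$ is constant away from one smooth point. Any first-order deformation of $C$ is trivial near that point, so $u$ extends to it. Thus the connecting map $H^0(\bbT_{\ffM_{g,n}}|_C)\to H^1(C,u^*\bbT_\ccX)$ is zero, and the embedding is an equality.
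\end{proof}

\section{Walls between stable maps and quasi-maps}\label{sec:walls}

Fix $e\ge1$. Let $\ffX_e\subset\ffQ$ be defined like $\ccQ_e$, but with $e$-tails allowed. Inside it, $\ccQ_e$ is the locus with no $e$-tail, and $\ccQ_{e-1}$ is the locus with no base point of length $e$. Up to and including Proposition \ref{prop:git}, we replace all stacks by their truncations.

\subsection{Comparison with projective space}

Let $\pi$ be the projection from the universal curve, and put $\ccL=(\det\mathbf R\pi_*u^*V)^{-1}$.

\begin{lemma}\label{lem:proper}
The morphism $\iota:\ffQ_{g,n}(X,\beta)\to\ffQ_{g,n}(\bbP^r,d)$ is representable and proper, and $\ccL$ is relatively ample.
\end{lemma}

\begin{proof}
An automorphism of a quasi-map which fixes the curve is trivial away from the base points, hence trivial. So $\iota$ is representable. Forgetting $m$ markings, without stabilising, gives smooth morphisms $\oQ_{g,n+m}(\bbP^r,d)\to\ffQ_{g,n}(\bbP^r,d)$. They cover the target as $m$ varies. The base change of $\iota$ is $\oQ_{g,n+m}(X,\beta)\to\oQ_{g,n+m}(\bbP^r,d)$, a morphism of proper stacks. So $\iota$ is proper.

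Ampleness can now be checked on fibres. The quasi-maps in one fibre have the same curve $C$ and the same base locus $\Delta$, and they agree on $C\setminus\Delta$. Fix one of them, $u_0$. For $m\gg0$ the bundles $u^*V$ form a family of subsheaves of $u_0^*V(m\Delta)$, with quotients supported on $\Delta$. This maps the fibre to a Quot scheme, and the Pl\"ucker bundle pulls back to $\ccL$. The map is injective on points. Indeed $GL(V)/G$ and $W$ are separated, so the $G$-structure on $u^*V$ and the section of the associated $W$-bundle are determined by their restrictions to $C\setminus\Delta$. The map is therefore finite, and $\ccL$ is ample on the fibre.
\end{proof}

\subsection{Local torus quotients}

Write $\ffX_e(\bbP^r)$ and $B_r=\ccQ_e(\bbP^r)$ for the stacks with target $\bbP^r$ and degree $d$. There is a morphism $\ffX_e(\bbP^r)\to B_r$ which contracts each $e$-tail to a base point of length $e$; see \cite[Proposition 2.21]{To11} and \cite[\S3.2]{St}. It twists the line bundle by $e$ times the divisor swept out by the $e$-tails, and it treats each section separately. Composing with $\iota$ gives $\rho:\ffX_e\to B_r$.

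We begin with $r=0$. Here a quasi-map is a curve with an effective divisor supported at smooth unmarked points, and the stacks are smooth.

\begin{construction}\label{con:Y}
Let $(\widehat C,D)$ be a point of $B_0$, and let $o_1,\dots,o_k$ be the points of multiplicity $e$ in $D$. Over a small affine \'etale neighbourhood $U_0$, the universal divisor is a disjoint union $D_1\sqcup\dots\sqcup D_k\sqcup D'$. Here $D_i$ has degree $e$ and passes through $o_i$, and $D'$ has multiplicities less than $e$. Choose a relative coordinate $z_i$ near $D_i$. After a translation of $z_i$, the equation of $D_i$ is
\[
z_i^e+f_{i2}z_i^{e-2}+\dots+f_{ie}=0,\qquad f_{ij}\in\ccO(U_0),
\]
and we may assume that $z_i=0$ is a section. By moving $D$ on the fixed curve $\widehat C$ we see that the $f_{ij}$ have independent differentials at our point. We shrink $U_0$ so that this holds everywhere. Then
\[
Y_0=\Spec\ccO(U_0)[t_i,x_{ij}]/(f_{ij}-t_i^jx_{ij})
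\]
is smooth. Let $T=\prod T_i=\Gm^k$ act so that $t_i$ has $T_i$-weight $-1$ and $x_{ij}$ has $T_i$-weight $j$.

Pull back the universal curve to $Y_0$ and blow up the loci $z_i=t_i=0$. This gives a nodal curve which has a tail with coordinate $w_i=z_i/t_i$ over $\{t_i=0\}$. The strict transform of $D_i$ has equation $w_i^e+\sum_jx_{ij}w_i^{e-j}=0$. We obtain a morphism
\[
\phi:[Y_0/T]\to\ffX_e(\bbP^0)\times_{B_0}U_0 .
\]
\end{construction}

\begin{lemma}
The morphism $\phi$ is an isomorphism.
\end{lemma}

\begin{proof}
Over a point of $U_0$, a tail can be attached in position $i$ exactly when $D_i$ is a single point, that is, when all $f_{ij}$ vanish. Such tails are classified by monic polynomials of degree $e$ modulo affine changes of coordinate. This is the groupoid of tuples $(x_{ij})_j$ modulo $T_i$. The absence of a tail corresponds to the free orbit $t_i\ne0$. So $\phi$ is an equivalence on groupoids of $\bbC$-points. It is an isomorphism between the loci with no $e$-tail, which are dense on both sides.

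The target has affine diagonal, because its curves are canonically polarised. Let $S$ be a smooth affine chart of the target. Its fibre product with $Y_0$ is affine, and $T$ acts freely on it. So the base change of $\phi$ to $S$ is a bijective birational morphism of smooth affine schemes. It is an isomorphism by Zariski's main theorem.
\end{proof}

Now let $b\in B_r$. A general linear combination of the sections of $b$ vanishes at each base point to order equal to its length. Its other zeros are simple, smooth and unmarked. Taking it as the first section, we get a morphism from an open neighbourhood $B'$ of $b$ to $B_0$. Both $B'\to B_0$ and $\ffX_e(\bbP^r)|_{B'}\to\ffX_e(\bbP^0)$ parametrise $r$ further sections of $\ccO(D)$, if we take $B'$ to be the whole locus where the first section defines a point of $B_0$. So both morphisms are affine. Put $U=B'\times_{B_0}U_0$. Then
\begin{equation}\label{eq:quotient}
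\ffX_e(\bbP^r)\times_{B_r}U=[Y_r/T],\qquad\ffX_e\times_{B_r}U=[Y/T].
\end{equation}
Here $Y_r$ is affine. By Lemma \ref{lem:proper}, $Y$ is projective over $Y_r$, with $\ccL$ ample. We say that this presentation is \emph{centred} at $b$. In particular $\ffX_e$ is of finite type.

The stabiliser of a point of $Y$ is the group of automorphisms of the quasi-map which induce the identity on the contracted curve. It is the product of the automorphism groups of the $e$-tails. So it is a product of subgroups of the $T_i$, and it contains $T_i$ exactly when there is a fixed tail in position $i$.

Curves with an $e$-tail form a divisor $E$ in the smooth stack of curves with a line bundle which satisfy the degree conditions of $\ffX_e$. We write $\ccO(E)$ also for the pull-back of its line bundle to $\ffX_e$. In \eqref{eq:quotient} the equation of $E$ is $t_1\cdots t_k$, so $\ccO(E)$ has a generator of weight $(1,\dots,1)$.

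\subsection{Refined stability conditions}

We attach a type to every $e$-tail and to every base point of length $e$.

For an $e$-tail with coordinate $w$, consider the family $u(w/\tau)$ as $\tau\to0$. For a base point $o$ of length $e$, consider the constant family on the blow-up of $C\times\bbA^1$ at $(o,0)$, over $\bbA^1\setminus0$. In both cases the induced family of quasi-maps to $\bbP^r$ extends over $0$, and the limit has an $e$-tail which carries a base point of length $e$. By Lemma \ref{lem:proper}, this extension lifts uniquely to $X$. By uniqueness the lift is equivariant, so the tail in the limit is fixed. Its type is by definition the type of the given tail or base point.

Uniqueness also shows that these types do not change when we glue a tail to a marking. A fixed tail and its base point have the same type.

\begin{definition}
For $s\in\bbQ$, let $\ffX_e^s\subset\ffX_e$ be the locus where every $e$-tail has height at most $s$ and every base point of length $e$ has height at least $s$.
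\end{definition}

\begin{proposition}\label{prop:git}
In \eqref{eq:quotient}, the preimage of $\ffX^s_e$ in $Y$ is the semistable locus for $\ccL(-sE)$. In particular $\ffX_e^s$ is open.
\end{proposition}

\begin{proof}
A point is semistable if some section over $[Y/T]$ of a positive power of $\ccL(-sE)$ does not vanish at it. By flat base change this does not depend on $U$. So we may assume that the presentation is centred at the image of the point. We use the Hilbert--Mumford criterion, which holds for schemes projective over an affine scheme \cite{GHH}.

Let $\nu$ be the cocharacter which multiplies $t_i$ by $\tau^{\nu_i}$. Its limit as $\tau\to0$ exists in $Y$ if and only if it exists in $Y_r$. On a tail, the sections are polynomials in $w_i$ of degree at most $e$. The coordinates of Construction \ref{con:Y} give one condition for each $i$ with $\nu_i\ne0$.
\begin{itemize}
\item If $\nu_i<0$, we need $t_i=0$, that is, an $e$-tail in position $i$. The polynomials then tend to their leading terms.
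\item If $\nu_i>0$, we need all sections to be divisible by $z_i^e$ when $t_i\ne0$, or by $w_i^e$ when $t_i=0$. That is, we need a base point of length $e$ in position $i$.
\end{itemize}
The family is constant away from the points $o_i$, so the limit is formed separately at each of them. At $o_i$ it is the fixed tail which defines the type $\alpha_i$ of the tail or base point. At the limit, $T_i$ acts on $\ccL$ with weight $h_{\alpha_i}$ and on $\ccO(E)$ with weight $1$. So the Hilbert--Mumford inequality for $\nu$ is
\[
\sum_i\nu_i(h_{\alpha_i}-s)\ge0 .
\]
These inequalities hold for all $\nu$ which have a limit exactly when the point lies in $\ffX^s_e$.
\end{proof}

We now return to derived stacks.

\begin{definition}\label{def:wall}
A \emph{wall} is the set of all types with a given degree $e$ and a given height $h$. Its stacks are
\[
\ffY=\ffX_e^h,\qquad\ffY^\pm=\ffX_e^{h\pm1/2}\subset\ffY .
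\]
We order the walls by increasing $e$, and then by decreasing $h$.
\end{definition}

The stacks $\ffY^\pm$ have no fixed tails, so they are Deligne--Mumford. We have $\ffX^s_e=\ccQ_{e-1}$ for $s\gg0$ and $\ffX^s_e=\ccQ_e$ for $s\ll0$. So the walls connect $\RM$ to $\RQ$ as stated in Theorem \ref{thm:wall}.

A \emph{decorated} stack is one obtained from $\ffY$ by applying \eqref{eq:decorate} finitely many times, with arbitrary types. It is quasi-smooth, because $X$ is smooth and $F$ is quasi-smooth. The tails of one of its points are those of the underlying quasi-map. \emph{From now on $\ffY$ may be decorated.} This changes only the summand $\bbL_0$ in Lemma \ref{lem:cotangent}.

\subsection{Cutting off fixed tails}

Let $\underline\alpha=(\alpha_1,\dots,\alpha_l)$ be types on the wall. Let $\ffZ_{\underline\alpha}\subset\Map(B\Gm^l,\ffY)$ be the locus where the $l$ factors rotate $l$ distinct fixed tails, of types $\alpha_1,\dots,\alpha_l$. By \eqref{eq:quotient} it is open and closed. Let $\ffS^\pm_{\underline\alpha}$ be its preimage in $\Map(\Theta^l_\pm,\ffY)$. Restriction to the closed point and to the open point of $\Theta_\pm^l$ gives correspondences
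\begin{equation}\label{eq:corr}
\ffZ_{\underline\alpha}\longleftarrow\ffS^\pm_{\underline\alpha}\longrightarrow\ffY .
\end{equation}
Write $\ffY_{\underline\alpha}$ for the fibre product in \eqref{eq:decorate}, before the quotient by $\Aut\mu$.

\begin{lemma}\label{lem:cut}
\begin{enumerate}
\item Gluing gives an equivalence $\ffY_{\underline\alpha}\times B\Gm^l\simeq\ffZ_{\underline\alpha}$, compatible with permutations of the tails.
\item The complement of $\ffY^\mp$ in $\ffY$ is the union of the images of the $\ffS^\pm_\alpha$, for $\alpha$ on the wall.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Given a family in $\ffY_{\underline\alpha}$ and a $\Gm^l$-torsor, twist the $l$ equivariant tails by the torsor and glue them to the last markings. A fixed tail on the wall satisfies both height conditions. Replacing a marking by a node changes none of the other conditions. So we get a morphism to $\ffZ_{\underline\alpha}$ which is an equivalence on groupoids of $\bbC$-points. It is \'etale by Lemma \ref{lem:cotangent}(1), hence an equivalence.

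(2) A point of $\ffY\setminus\ffY^-$ has an $e$-tail of height $h$. The degeneration which defines the type of this tail stays in $\ffY$, and it is a point of some $\ffS^+_\alpha$. Conversely, a point of $\ffS_\alpha^+$ violates the Hilbert--Mumford inequality for $s=h-1/2$. The argument for $\ffY^+$ and base points is the same.
\end{proof}

\section{Local charts}\label{sec:local}

\subsection{Constructions}

Let $H=T_1\times\dots\times T_k\times\Gamma$, where $T_i=\Gm$ and $\Gamma$ is finite abelian.

\begin{definition}
A \emph{standard algebra} is a Koszul algebra $A$ over a polynomial ring $P$, with finitely many $H$-homogeneous generators: even ones in degree $0$ and odd ones in degree $-1$. We require that each generator have non-zero weight for at most one $T_i$.
\end{definition}

We name the sets of generators moved by $T_i$ as follows.
\begin{center}
\begin{tabular}{c|cc}
&even&odd\\\hline
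positive $T_i$-weight&$x_i$&$\xi_i$\\
negative $T_i$-weight&$y_i$&$\zeta_i$
\end{tabular}
\end{center}
Let $a_i^+,a_i^-,b_i^+,b_i^-\ge0$ be the absolute values of the total $T_i$-weights of $x_i,y_i,\xi_i,\zeta_i$, in this order. Put $\ffU=[\Spec A/H]$ and $\ccD(A)=\Db(\ffU)$. The objects of $\ccD(A)$ are the equivariant dg modules which are perfect over $P$. Put
\[
\ffU^+=\ffU\setminus\bigcup_i\{x_i=0\},\qquad\ffU^-=\ffU\setminus\bigcup_i\{y_i=0\}.
\]
For $J\subset\{1,\dots,k\}$ put
\[
A^+_J=A/(y_i,\zeta_i)_{i\in J},\quad A_J^-=A/(x_i,\xi_i)_{i\in J},\quad A^0_J=A/(x_i,y_i,\xi_i,\zeta_i)_{i\in J}.
\]
The algebra $A_J^0$ is also the part of $A_J^\pm$ of weight zero for $T_J=\prod_{i\in J}T_i$.

\begin{definition}
A \emph{chart} of $\ffY$ is an \'etale morphism $\ffU\to\ffY$ from such a stack, together with types $\alpha_1,\dots,\alpha_k$ on the wall, such that:
\begin{enumerate}
\item at each point of $\ffU$, the rotation groups of the fixed tails are exactly the $T_i$ which fix the point, and $T_i$ rotates a tail of type $\alpha_i$;
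\item $a_i^\pm-b_i^\pm=\eta^\pm_{\alpha_i}$ for all $i$.
\end{enumerate}
\end{definition}

Given a morphism $t_0\ffY\to M$ and an \'etale morphism $S\to M$, we write $\ffY_S\to\ffY$ for the induced \'etale morphism.

\begin{proposition}\label{prop:charts}
There is a morphism from $t_0\ffY$ to a Deligne--Mumford stack $M$ of finite type, such that every point of $M$ has an affine \'etale neighbourhood $S$ for which $\ffY_S$ is a chart.

We can arrange that the closed point $(C,u)$ of $\ffY$ over the given point is an $H$-fixed point of $\Spec A$, and that $\xi_i,\zeta_i$ form a basis of the space $H^{-1}(\bbL_i)$ of Lemma \ref{lem:cotangent}. In particular, if no fixed tail on the wall is positively (resp.\ negatively) obstructed, we can take all $\xi_i$ (resp.\ all $\zeta_i$) to be empty.
\end{proposition}

\begin{proof}
Without decorations, take $M=\Proj_{B_r}\bigoplus_{m\ge0}\mathbf R^0\rho_*\ccL(-hE)^{\otimes m}$, formed on truncations. By Proposition \ref{prop:git}, $M\times_{B_r}U$ is the GIT quotient of $Y$. The evaluation maps factor through $M$, and permutations of markings act on it. So in the decorated case we apply \eqref{eq:decorate} to $M$ and truncate. In all cases $t_0\ffY\to M$ is \'etale locally of the form $[\Spec R'/T]\to\Spec(R')^T$.

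Choose a point $o$ in the closed orbit over the given point, and let $H$ be its stabiliser. The identity component $H^0$ is the product of the rotation groups of the fixed tails, which we renumber $T_1,\dots,T_k$. Lift a basis of the characters of $T/H$, and their inverses, from the orbit to homogeneous elements of $R'$. After inverting their product, which is invariant, we get an equivariant map $\Spec R'\to T/H$. So $[\Spec R'/T]=[\Spec R/H]$, where $\Spec R$ is the fibre through $o$.

Quasi-coherent sheaves on $[\Spec R/H]$ have no higher cohomology, so the map to $BH$ extends to the derived stack. Hence $\ffY_S=[\Spec A/H]$ for a quasi-smooth algebra $A$ with $H^0(A)=R$.

Choose homogeneous generators of $R^{H^0}$. Choose also homogeneous lifts of a basis of the part of the cotangent space at $o$ on which $H^0$ acts non-trivially. Every weight space of $R$ is a finite $R^H$-module. So by Nakayama's lemma these elements generate $R$, after we invert an invariant function which is non-zero at $o$. We obtain a quasi-smooth equivariant embedding of $\Spec A$ in an affine space. Lift a homogeneous basis of its conormal space at $o$. This presents $A$ as a Koszul algebra, again after inverting an invariant function. Inverting an invariant amounts to adding one invariant variable and one invariant equation.

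By construction, the generators of non-zero $H^0$-weight form a basis of the cohomology of $\bbL_1\oplus\dots\oplus\bbL_k$. By Lemma \ref{lem:cotangent}, $A$ is standard and satisfies condition (2). Finally, the components of the $T_i$-fixed locus which miss $o$ have closed images in $S$ which miss the given point. Removing these images gives condition (1).
\end{proof}

Maps from $B\Gm^l$ or $\Theta^l_\pm$ to a Deligne--Mumford stack are constant. So the correspondences \eqref{eq:corr} commute with \'etale base change on $M$. Over a chart $\ffY_S$, they are disjoint unions of correspondences
\begin{equation}\label{eq:localcorr}
[\Spec A^0_J/H]\longleftarrow[\Spec A^\pm_J/H]\longrightarrow[\Spec A/H].
\end{equation}
There is one term for each injection $\{1,\dots,l\}\to\{1,\dots,k\}$ which preserves types, and $J$ is its image.

By Lemma \ref{lem:cut}(1), $\ffY_{\underline\alpha}$ is, over $S$, the disjoint union of the stacks $[\Spec A_J^0/(H/T_J)]$. These are charts for the remaining indices. The splitting of $B\Gm^l$ given by $H$ may differ from that of Lemma \ref{lem:cut}. They differ by line bundles of weight zero for the remaining $T_i$, which will play no role. By Lemma \ref{lem:cut}(2), in all these charts the two stable loci are $\ffU^+$ and $\ffU^-$.

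\subsection{Properties}\label{ss:properties}

Let $A$ be a standard algebra. Define
\[
\Upsilon_J^\pm:\ccD(A_J^0)\to\ccD(A),\qquad K\mapsto K\otimes_{A^0_J}A^\pm_J .
\]
This is pull-back and push-forward along \eqref{eq:localcorr}. It is the composite of the functors $\Upsilon^\pm_i$ for $i\in J$, in any order.

Let $A_i^\flat\subset A$ be the subalgebra which omits $\xi_i$ and $\zeta_i$. For $N\in\ccD(A)$ put
\[
\sigma_iN=N\otimes_{A_i^\flat}A_i^0=N\otimes_{\bbC[x_i,y_i]}\bbC\ \in\ \ccD(A^0_i).
\]
Let $\sigma_{i,m}N$ be its summand of $T_i$-weight $m$, and let $\wt_i(N)$ be the finite set of $m$ with $\sigma_{i,m}N\ne0$. For $l\ne i$ we have
\begin{equation}\label{eq:others}
\wt_l(\sigma_{i,m}N)\subset\wt_l(N),\qquad\wt_l(\Upsilon^\pm_iK)\subset\wt_l(K).
\end{equation}
The first inclusion holds because $\sigma_i$ and $\sigma_l$ commute. The second holds because, over $\bbC[x_l,y_l]$, the module $\Upsilon_i^\pm K$ is a finite extension of sums of shifts of $K$, with no change of $T_l$-weight.

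\begin{definition}
For $p,q\in\bbZ^k$, the \emph{window} $\ccW[p,q]\subset\ccD(A)$ consists of the $N$ with
\[
\wt_i(N)\subset[\,p_i-b_i^-,\ q_i+b_i^+\,]\quad\text{for all }i .
\]
The category $\ccP[p,q]$ consists of the perfect complexes whose fibres at $T_i$-fixed points have $T_i$-weights in $[p_i,q_i]$, for all $i$.
\end{definition}

We have $\ccP[p,q]\subset\ccW[p,q]$, since $\sigma_iN=N\otimes_A(A_i^0\otimes\Lambda[\xi_i,\zeta_i])$.

Reversing all weights exchanges the signs $+$ and $-$. So every statement below has a \emph{mirror}, and we prove only one of the two.

\begin{lemma}\label{lem:top}
Fix $i$ and omit it from the notation. Let $K\in\ccD(A^0)$ be non-zero of pure weight $v$, and put $m=v+b^+$. Let $\det\xi$ be the graded line spanned by the product of the generators $\xi$.
\begin{enumerate}
\item The least and greatest elements of $\wt(\Upsilon^+K)$ are $v-a^-$ and $m$. We have $\sigma_m\Upsilon^+K=K\otimes\det\xi$.
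\item If $\wt(N)\le m$, then $\sigma_m$ induces an isomorphism
\[
\Hom_A(N,\Upsilon^+K)\simeq\Hom_{A^0}(\sigma_mN,K\otimes\det\xi).
\]
\item The duality $\bbD=\Hom_P(-,P)$ of $\ccD(A)$ changes the signs of all the sets $\wt_l$. It sends $\Upsilon^+K$ to an object $\Upsilon^+K''$ with $K''$ of pure weight.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $K'=K\otimes\det\xi$.

(1) We have $\Upsilon^+K=K\otimes\bbC[x]\otimes\Lambda[\xi]$, where $y$ acts by zero and $d\xi\in(x)$. So as a complex of graded vector spaces, $\sigma\Upsilon^+K$ is $K\otimes\Lambda[\xi]\otimes\Lambda[\hat y]$, where the $\hat y$ are odd variables with the weights of the $y$. This gives the extreme weights. Setting $x=0$ and taking the top coefficient in $\xi$ is an $A^\flat$-linear map $\Upsilon^+K\to K'$. It induces the isomorphism in weight $m$.

(2) Let $A'=A^\flat[\zeta]$, so that $A=A'[\xi]$ and $A'/(y,\zeta)=A^0[x]$. Then $\Upsilon^+K=A\otimes_{A'}K[x]$. The top coefficient in $\xi$ identifies this module with $\Hom_{A'}(A,K'[x])$. Hence
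\[
\Hom_A(N,\Upsilon^+K)=\Hom_{A'}(N,K'[x]).
\]
Compute $N\otimes_{A'}A^0$ with the bar resolution relative to $A^\flat$. The $A^\flat$-module $A'/A^\flat$ is semi-free on finitely many generators of negative weight. So the cone of
\begin{equation}\label{eq:bar}
N\otimes_{A^\flat}A^0\to N\otimes_{A'}A^0
\end{equation}
has an exhaustive increasing filtration by copies of $N\otimes_{A^\flat}A^0$ moved to strictly lower weights. Therefore $N\otimes_{A'}A^0$ has weights at most $m$, and its part of weight $m$ is $\sigma_mN$.

The module $K'[x]$ is complete for its decreasing filtration by weight. Its first graded piece is $K'$. The other graded pieces are $A^0$-modules of weight greater than $m$, so $\Hom_{A'}(N,-)$ vanishes on them. Thus $\Hom_{A'}(N,K'[x])=\Hom_{A^0}(\sigma_mN,K')$. This identification is composition with the projection used in (1), so it is induced by $\sigma_m$.

(3) The first claim holds because $N$ is perfect over $P$. The functor $\bbD$ is Grothendieck duality, up to a shift and a character. Up to shifts and characters, it commutes with push-forward along the closed embedding $\Spec A^+\to\Spec A$ and with pull-back along the quasi-smooth morphism $\Spec A^+\to\Spec A^0$.
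\end{proof}

For the rest of this section, fix $p,q$ with $q_i-p_i+1=a_i^--b_i^-$. The interval which defines $\ccW[p,q]$ is then $[q_i+1-a_i^-,\,q_i+b_i^+]$. For $j\in\bbZ^k$ with support $J$, put
\begin{equation}\label{eq:v}
v_i=q_i+j_i\quad\text{if }j_i>0,\qquad v_i=q_i+j_i+1\quad\text{if }j_i<0 .
\end{equation}
Let $\ccW_j\subset\ccD(A_J^0)$ consist of the objects which have pure $T_i$-weight $v_i$ for $i\in J$ and satisfy the window condition for $i\notin J$. Let $\ccC_j=\Upsilon_J^+(\ccW_j)$. In particular $\ccC_0=\ccW[p,q]$.

\begin{proposition}\label{prop:localSOD}
\begin{enumerate}
\item $\Upsilon_J^+$ is fully faithful on $\ccW_j$.
\item $\Hom(\ccC_j,\ccC_{j'})=0$ if $j_i<j'_i$ for some $i$.
\item Every object of $\ccD(A)$ is a finite extension of objects of the $\ccC_j$.
\item For $\delta\in\bbZ^k_{\ge0}$, the $\ccC_j$ with $0\le j_i\le\delta_i$ for all $i$ generate $\ccW[p,q+\delta]$.
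\end{enumerate}
\end{proposition}

\begin{proof}
(1) By Lemma \ref{lem:top}(1) and (2), each $\Upsilon_i^+$ is fully faithful on objects of a given pure $T_i$-weight. Compose these functors.

(2) By \eqref{eq:others} and Lemma \ref{lem:top}(1), an object of $\ccC_j$ has $\wt_i$ in $[v_i-a_i^-,v_i+b_i^+]$ if $j_i\ne0$, and in $[q_i+1-a_i^-,q_i+b_i^+]$ if $j_i=0$. Suppose that $j_i<j_i'$. If $j'_i>0$, then $\wt_i<v'_i+b_i^+$ on $\ccC_j$, and Lemma \ref{lem:top}(2) gives the vanishing. Otherwise $j_i<0$, and $\wt_i>v_i-a_i^-$ on $\ccC_{j'}$. We apply $\bbD$ and use Lemma \ref{lem:top}(2) again.

(3) Let $N\in\ccD(A)$, and suppose that $m=\max\wt_i(N)$ exceeds $q_i+b_i^+$. Choose $K$ with $K\otimes\det\xi_i=\sigma_{i,m}N$. By Lemma \ref{lem:top}(2), there is a map $N\to\Upsilon_i^+K$ which induces an isomorphism on $\sigma_{i,m}$. Its fibre has $\wt_i<m$. Any new element of $\wt_i$ is at least $m-b_i^+-a_i^-\ge q_i+1-a_i^-$. By \eqref{eq:others}, the sets $\wt_l$ for $l\neq i$ do not grow.

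By duality we can remove in the same way a least weight below $q_i+1-a_i^-$. Any new weight is then at most $q_i+b_i^+$. After finitely many steps for each $i$ we reach an object of $\ccC_0$. So $N$ is a finite extension of an object of $\ccC_0$ and of objects $\Upsilon_i^+K$ with $K$ of pure $T_i$-weight. Every integer is of the form \eqref{eq:v} for exactly one $j_i\ne0$. By induction on $k$, applied to $A_i^0$, each $\Upsilon_i^+K$ is a finite extension of objects of the $\ccC_j$ with this value of $j_i$.

(4) These $\ccC_j$ lie in $\ccW[p,q+\delta]$ by the bounds in (2). For $N\in\ccW[p,q+\delta]$, the procedure in (3) removes only greatest weights. The objects $K$ which it uses have $T_i$-weight in $(q_i,q_i+\delta_i]$. By \eqref{eq:others} they lie in the enlarged window for the other indices. We conclude by the same induction.
\end{proof}

Let $\ccK\subset\ccD(A)$ be the subcategory generated by the $\ccC_j$ with $j\ne0$. By the proof above, it contains the images of all the $\Upsilon_i^+$. Its objects vanish on $\ffU^-$.

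\begin{proposition}\label{prop:restrict}
\begin{enumerate}
\item If all $\xi_i$ are empty, then every object of $\ccD(A)$ which vanishes on $\ffU^-$ lies in $\ccK$.
\item Suppose that $k=1$ and that $o$ is an $H$-fixed point at which $H^{-1}(\bbL_A|_o)$ has a positive weight. Then the skyscraper sheaf $\bbC_o$ is not a direct summand of an object of $\ccK$.
\item If all $\zeta_i$ are empty, then the $\Upsilon_J^+$ preserve perfect complexes, and restriction $\ccP[p,q]\to\Perf(\ffU^-)$ is an equivalence.
\item If all $\xi_i$ and $\zeta_i$ are empty, then $\ccP=\ccW\cap\Perf$ for any bounds. The components in $\ccW_j$ of an object of $\ccP[p,q+\delta]$ are perfect.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By d\'evissage we may assume that the object $N$ is a module over $A_i^+=A_i^0[x_i]$ for some $i$. Its $T_i$-weights are bounded below. Let $K\in\ccD(A_i^0)$ be its summand of least weight, and consider $\Upsilon_i^+K=K[x_i]\to N$. Passing to the cone removes the least of the finitely many weights of $N\otimes_{\bbC[x_i]}\bbC$. After finitely many steps this complex is zero. Then so is the module, by the graded Nakayama lemma.

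(2) In the notation of Lemma \ref{lem:top},
\[
\Upsilon^+K\otimes_A\bbC_o=(K[x]\otimes_{A'}A^0)\otimes_{A^0}\bbC_o .
\]
By the filtration of the cone of \eqref{eq:bar}, its weights are bounded above. So $N\otimes_A\bbC_o$ has weights bounded above for every summand $N$ of an object of $\ccK$. But $\bbC_o\otimes_A\bbC_o=\Sym(\bbL_A|_o[1])$ contains all powers of an even class of positive weight.

(3) Here $A_J^+$ is the derived quotient of $A$ by the $y_i$ with $i\in J$, so it is a perfect $A$-module. This gives the first claim.

Let $N',N''\in\ccP[p,q]$ and $N=(N')^\vee\otimes N''$. Then $N\otimes_AA_i^0$ has $T_i$-weights at least $p_i-q_i=1-a_i^-$. By the graded Nakayama lemma, so has $N\otimes_AA_i^+$. The local cohomology of $\bbC[y_i]$ at the origin has an exhaustive filtration by lines of weight at least $a_i^-$. So the local cohomology of $N$ along $\{y_i=0\}$ has only positive $T_i$-weights. This remains true after taking local cohomology along $\{y_l=0\}$ for $l\ne i$, because $y_l$ has $T_i$-weight zero. By Mayer--Vietoris, the local cohomology of $N$ along $\ffU\setminus\ffU^-$ has no $H$-invariants. This proves full faithfulness.

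The image is a thick subcategory. Since $\ffU^-$ is quasi-affine over $BH$, the line bundles given by characters of $H$ generate $\Perf(\ffU^-)$ as a thick subcategory. The Koszul complex of $y_i$ is exact on $\ffU^-$. Its two end terms differ by $a_i^-$ in $T_i$-weight, and its other terms lie strictly between them. Using it repeatedly for each $i$, we express all these line bundles by those with weights in $\prod[p_i,q_i]$.

(4) Now $\sigma_i=-\otimes_AA_i^0$, which gives the first claim. Both $\sigma_i$ and $\Upsilon_i^+$ preserve perfect complexes. So the proof of Proposition \ref{prop:localSOD}(4) uses only perfect objects.
\end{proof}

\section{Main theorems}\label{sec:main}

\subsection{Crossing one wall}\label{ss:onewall}

Let $\ffY$ be the stack of a wall, possibly decorated. Fix a morphism $t_0\ffY\to M$ to a Deligne--Mumford stack of finite type, such that $\ffY$ is a finite disjoint union of charts \'etale locally on $M$. Proposition \ref{prop:charts} provides one. If the labels of $\mu$ are on the wall, the composite of gluing with this morphism has the same property for $\ffY_\mu$, by the discussion after \eqref{eq:localcorr}. So everything below applies to $\ffY_\mu$ as well.

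\begin{definition}
Let $p,q$ be integer-valued functions on the types of the wall. The \emph{window} $\ccW[p,q]\subset\Db(\ffY)$ consists of the objects which lie in the local window of each of these charts, with $p_i=p_{\alpha_i}$ and $q_i=q_{\alpha_i}$. We define $\ccP[p,q]$ in the same way.
\end{definition}

\begin{lemma}
These conditions do not depend on the presentation of a chart, and they are \'etale local on $M$.
\end{lemma}

\begin{proof}
For $\ccP$ this is clear. By Lemma \ref{lem:top}(2), we have $\wt_i(N)\le q_i+b_i^+$ if and only if $\Hom(N,\Upsilon_i^+K)=0$ for all $K$ of pure weight greater than $q_i$. By the mirror statement, $\wt_i(N)\ge p_i-b_i^-$ if and only if $\Hom(N,\Upsilon_i^-K)=0$ for all $K$ of pure weight less than $p_i$. The functors $\Upsilon^\pm_i$ come from \eqref{eq:corr}, so they do not depend on the presentation.

An affine \'etale base change on $M$ adds only invariant variables and invariant equations to $A$. So it gives a chart, and it replaces $\sigma_{i,m}N$ by its \'etale pull-back. The vanishing of $\sigma_{i,m}N$ is therefore a local condition.
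\end{proof}

Suppose now that $q-p+1=\eta^-$. Let $\mu$ be a multiset of labels $(\alpha_i,j_i)$ with $\alpha_i$ on the wall and $j_i\ne0$. Formula \eqref{eq:v} gives a character $v$ of $\Gm^l$, which is fixed by $\Aut\mu$. By Lemma \ref{lem:cut}(1), the external product with $v$ is a functor from $\Db(\ffY_\mu)$ to $\Db([\ffZ_{\underline\alpha}/\Aut\mu])$. Pulling back to $[\ffS^+_{\underline\alpha}/\Aut\mu]$ and pushing forward, we get
\[
\Upsilon_\mu:\Db(\ffY_\mu)\to\Db(\ffY).
\]
Let $\ccW_\mu[p,q]$ denote the window of $\ffY_\mu$.

\begin{proposition}\label{prop:global}
The functor $\Upsilon_\mu$ is fully faithful on $\ccW_\mu[p,q]$. The images, ordered by decreasing $\sum j_i$ with ties broken arbitrarily, form a semiorthogonal decomposition of $\Db(\ffY)$. For a function $\delta\ge0$ on the types of the wall, those with $1\le j_i\le\delta_{\alpha_i}$ for all $i$ form a semiorthogonal decomposition of $\ccW[p,q+\delta]$.
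\end{proposition}

\begin{proof}
Over a chart, $\Aut\mu$ acts freely on the injections which index \eqref{eq:localcorr}. The orbits correspond to those $j\in\bbZ^k$ for which the multiset $\{(\alpha_i,j_i):j_i\ne0\}$ is $\mu$. So over the chart $\ccW_\mu[p,q]$ is the product of the categories $\ccW_j$ for these $j$, and $\Upsilon_\mu$ is the sum of the functors $\Upsilon_J^+$.

If $j\ne j'$ and $\sum j_i\le\sum j'_i$, then $j_i<j_i'$ for some $i$, and so $\Hom(\ccC_j,\ccC_{j'})=0$. In particular, distinct $\ccC_j$ with the same sum are orthogonal in both directions. So over a chart all claims follow from Proposition \ref{prop:localSOD}.

The categories $\Db(\ffY_S)$ form a sheaf on the small \'etale site of $M$. The windows are subsheaves, and the $\Upsilon_\mu$ are morphisms of sheaves. Global $\Hom$ complexes are limits of local ones, so full faithfulness and semiorthogonality hold globally. The filtration of an object by a semiorthogonal sequence is unique up to a contractible choice. So the local filtrations and their graded pieces glue. The resulting filtration is finite because $M$ is quasi-compact.
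\end{proof}

Put $\delta=\max(\eta,0)$. The categories of Theorem \ref{thm:wall} are
\[
\ccW=\ccW[1-\eta^-,\delta],\qquad
\ccW^-_\mu=\ccW_\mu[1-\eta^-,0],\qquad
\ccW^+_\mu=\ccW_\mu[\delta+1-\eta^+,\delta].
\]

\begin{proof}[Proof of Theorem \ref{thm:wall}]
The walls are those of Definition \ref{def:wall}.

(1) The second decomposition is Proposition \ref{prop:global}. The interval of $\ccW$ is obtained from that of $\ccW^+_\emptyset$ by lowering its left end by $\delta-\eta=\max(-\eta,0)$. So the first decomposition is the mirror of Proposition \ref{prop:global}.

(2) By symmetry we treat the sign $-$. Replacing $\ffY$ by $\ffY_\mu$, we may assume that $\mu=\emptyset$. Let $\ccK\subset\Db(\ffY)$ be generated by all components in Proposition \ref{prop:global} other than $\ccW^-_\emptyset$. Then $\ccW_\emptyset^-\simeq\Db(\ffY)/\ccK$. The category $\ccK$ is contained in the kernel $\ccN$ of restriction to $\ffY^-$, and $\Db(\ffY)/\ccN\simeq\Db(\ffY^-)$. So $\ccW^-_\emptyset\to\Db(\ffY^-)$ is a Verdier quotient. It is an equivalence if and only if $\ccK=\ccN$.

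(3) Suppose that no fixed tail on the wall is positively obstructed. Then we can use charts with no $\xi_i$. By Proposition \ref{prop:restrict}(1), an object of $\ccW^-_\mu$ which vanishes on $\ffY^-_\mu$ is zero in each chart. So restriction is an equivalence.

Conversely, let $u$ be a positively obstructed fixed tail on the wall, and take $\beta$ to be its class. Glue $u$ to a constant map from a stable curve of genus $g$ with $n+1$ markings. Since $d=e$, the torus in \eqref{eq:quotient} has rank one, and it fixes this point. So the point is closed in $\ffY$. The structure sheaf of its residual gerbe lies in $\ccN$. By Lemma \ref{lem:cotangent}(3), Proposition \ref{prop:restrict}(2) applies to a chart at this point. So the sheaf does not lie in $\ccK$, and restriction is not an equivalence. The statement for the sign $+$ is the mirror.
\end{proof}

Parts (1) and (2), and the ``if'' direction of (3), have been proved for decorated stacks too.

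\begin{remark}
The proof of (3) is local. So in general the kernel of $\ccW^-_\emptyset\to\Db(\ffY^-)$ is supported over the image in $M$ of the quasi-maps with a positively obstructed fixed tail.
\end{remark}

\subsection{Crossing all walls}

We need a formal lemma.

\begin{lemma}\label{lem:formal}
Let $\ccT=\langle\ccA_1,\dots,\ccA_m\rangle$.
\begin{enumerate}
\item Given Verdier quotients $\ccA_i\to\ccB_i$, some Verdier quotient of $\ccT$ has a semiorthogonal decomposition $\langle\ccB_1,\dots,\ccB_m\rangle$.
\item Given Verdier quotients $\ccB_i\to\ccA_i$, the category $\ccT$ is a Verdier quotient of a category with a semiorthogonal decomposition $\langle\ccB_1,\dots,\ccB_m\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By induction we may assume that $m=2$. Divide $\ccT$ by the objects whose two components lie in the kernels. The inclusions of the $\ccA_i$ and their adjoint projections preserve these subcategories. So they descend to the quotients, together with the adjunctions and the decomposition triangle.

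(2) Put $\ccA=\prod\ccA_i$ and $\ccB=\prod\ccB_i$. Let $\ccT'=\ccT\times_\ccA\ccB$, where $\ccT\to\ccA$ takes components. Morphism complexes in $\ccT'$ are fibre products. It follows that the evident functors $\ccB_i\to\ccT'$ are fully faithful and semiorthogonal, and that the filtration of an object of $\ccT$ lifts to any object over it. So $\ccT'=\langle\ccB_1,\dots,\ccB_m\rangle$.

The projection $\ccT'\to\ccT$ is essentially surjective, and its kernel is the kernel $\ccN$ of $\ccB\to\ccA$. In $\ccT'/\ccN$, the complex of morphisms from $(t,b)$ to $(t',b')$ is the filtered colimit of
\[
\Hom_\ccT(t,t')\times_{\Hom_\ccA(b,b')}\Hom_\ccB\bigl(b,\mathrm{cone}(c\to b')\bigr)
\]
over all $c\to b'$ with $c\in\ccN$. The colimit of the last factor is $\Hom_\ccA(b,b')$. So the result is $\Hom_\ccT(t,t')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Since $\eta\ge0$, at each wall we have $\ccW=\ccW_\emptyset^+=\langle\ccW_\mu^-:\mu\in I^-\rangle$. We first record what this gives for one wall, possibly decorated, in each of the three cases.

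In case (1), Theorem \ref{thm:wall} gives $\Db(\ffY^+)=\langle\ccW_\mu^-\rangle$, and $\Db(\ffY^-_\mu)$ is a Verdier quotient of $\ccW^-_\mu$. We can use charts with no $\zeta_i$. By Proposition \ref{prop:restrict}(3) and descent, $\Perf(\ffY_\mu^-)$ is equivalent to the subcategory $\ccP[1-\eta^-,0]$ of $\ccW_\mu^-$, and $\Upsilon_\mu$ sends it to perfect complexes. So the categories $\Perf(\ffY^-_\mu)$ form a semiorthogonal sequence in $\Perf(\ffY^+)$. The complex $(\bbE_u)_{<0}$ is concentrated in degree $0$, so $\eta^-\ge1$. Hence $\ccO_\ffY\in\ccP[1-\eta^-,0]$, and the embedding for $\mu=\emptyset$ sends $\ccO$ to $\ccO$.

In case (2), Theorem \ref{thm:wall} shows that $\Db(\ffY^+)$ is a Verdier quotient of $\ccW=\langle\Db(\ffY^-_\mu)\rangle$.

In case (3) we get $\Db(\ffY^+)=\langle\Db(\ffY_\mu^-)\rangle$. By the mirror of Proposition \ref{prop:restrict}(3), every perfect complex on $\ffY^+$ extends to a perfect object of $\ccW$. By Proposition \ref{prop:restrict}(4), its components are perfect. So $\Perf(\ffY^+)=\langle\Perf(\ffY^-_\mu)\rangle$.

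Now cross the walls in order. The stack $\ffY^-_\nu$ of one wall is the decorated stack $\ffY^+_\nu$ of the next. If the labels of $\nu$ lie on earlier walls and those of $\mu$ on the present one, then $\Aut(\nu+\mu)=\Aut\nu\times\Aut\mu$. Hence $(\ffY_\nu)_\mu=\ffY_{\nu+\mu}$. Each element of $I$ is in exactly one way a sum of multisets on the successive walls. The theorem follows by descending induction on the wall, for all decorations $\nu$ at once. In cases (1) and (2) the inductive step uses the corresponding part of Lemma \ref{lem:formal}, and the fact that Verdier quotients compose. The resulting order on $I$ is lexicographic in the walls, and $\emptyset$ comes last.
\end{proof}

Corollary \ref{cor:examples} now follows from \S\ref{ss:examples}.

\subsection{Projective space and the contraction morphism}

\begin{proof}[Proof of Theorem \ref{thm:Pr}]
Part (1) is Theorem \ref{thm:all}(3), by Lemma \ref{lem:signs}(2) and Example \ref{ex:ci}. Part (3) follows from (1), because $G$-theory is additive in semiorthogonal decompositions and is unchanged by truncation.

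For (2) we recall the construction of $\oc$ in \cite[\S5.3]{KMMP}. Let $C$ be a curve with a line bundle $L$. Remove the maximal unmarked rational trees which meet the rest of $C$ in one point $o_i$, and let $\widehat C$ be what remains. If these trees have degrees $\delta_i$, put $\widehat L=L|_{\widehat C}(\sum\delta_io_i)$. This defines a morphism between smooth stacks of curves with line bundles. It lifts to the derived stacks of sections through the map
\[
\RG(C,L)\to\RG(\widehat C,L|_{\widehat C})\to\RG(\widehat C,\widehat L).
\]
The sections are not required to be free of base points. So $\oc$ is defined on the union of all the $\ffX_e$. It takes values in $\RQ=\RQ_{g,n}(\bbP^r,d)$, and it is the identity on $\RQ$.

Both maps above are surjective on $H^1$, and a morphism between smooth stacks is quasi-smooth. So the relative tangent complex of $\oc$ lies in degrees at most $1$. Thus $\oc$ is quasi-smooth, and $\oc^*$ preserves $\Db$.

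There is one wall for each $e$, with $\ffY=\ffX_e$ and $\ccW_\emptyset^-=\ccW[0,0]$. Let $N\in\Db(\RQ)$. Since $\RQ$ is Deligne--Mumford, the rotation of a fixed tail acts trivially on the fibre of $\oc^*N$. In a chart with no $\xi_i$ and no $\zeta_i$, the functor $\sigma_i$ is restriction to the fixed locus. So $\sigma_{i,m}\oc^*N$ has zero fibres for $m\ne0$, and hence vanishes. Therefore $\oc^*N|_{\ffX_e}$ lies in $\ccW^-_\emptyset$. It follows that the embedding $\Db(\ccQ_e)\simeq\ccW_\emptyset^-\to\Db(\ccQ_{e-1})$ sends $\oc^*N|_{\ccQ_e}$ to $\oc^*N|_{\ccQ_{e-1}}$, naturally in $N$. Composing these embeddings for $e=d,\dots,1$ proves (2).
\end{proof}

By adjunction and the Yoneda lemma, full faithfulness of $\oc^*$ gives $\oc_*\ccO=\ccO$. This is the theorem of \cite{KMMP}, which we have not used.

\begin{example}[Conics in the plane]
Take $g=0$ and $n=d=r=2$. Then $\eta_1=1$ and $\eta_2=7$. The components of $\Db(\oM_{0,2}(\bbP^2,2))$ are the derived categories of $\oQ_{0,2}(\bbP^2,2)$, of $\oQ_{0,3}(\bbP^2,1)$, of $[\oM_{0,4}/S_2]\times\bbP^2$, and of seven copies of $\bbP^2$. As a check, one can compute orbifold Euler characteristics by torus localisation. They satisfy $102=45+24+12+7\cdot3$.

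If we present $\bbP^2$ as $\Gr(2,3)$ instead, the types $(1,0)$, $(2,0)$, $(1,1)$ have $\eta=0,3,4$. The same check reads $102=72+3\cdot6+4\cdot3$.
\end{example}

\subsection{The Verdier quotient is necessary}

\begin{proposition}\label{prop:quadric}
Let $X\subset\bbP^r$ be a smooth quadric with $r\ge4$, presented by its cone. Then $X$ satisfies the hypotheses of Theorem \ref{thm:all}(1), but there is no fully faithful exact functor
\[
\Db(\RQ_{0,2}(X,1))\to\Db(\RM_{0,2}(X,1)).
\]
\end{proposition}

\begin{proof}
The first claim is part of Corollary \ref{cor:examples}. Evaluation identifies $\RQ_{0,2}(\bbP^r,1)$ with $\bbP^r\times\bbP^r$. Let $\langle\,,\rangle$ be the bilinear form of $X$. Then $\RQ_{0,2}(X,1)$ is the derived zero locus of the three equations $\langle x,x\rangle=\langle x,y\rangle=\langle y,y\rangle=0$. They cut out a complete intersection, and their differentials are dependent along $x=y$. So $\RQ_{0,2}(X,1)$ is a singular classical scheme. The skyscraper sheaf of a singular point has non-zero self-extensions in infinitely many degrees.

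On the other hand $X$ is homogeneous, so $\RM_{0,2}(X,1)$ is a smooth projective variety. Every object of its bounded derived category has self-extensions in only finitely many degrees.
\end{proof}

\end{document}
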